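\documentclass[11pt]{amsart}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tM}{\widetilde M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
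\DeclareMathOperator{\dv}{div}

\title[Hidden interfaces in MCF]{Hidden Interfaces in Mean Curvature Flow:\\ A counterexample to energy convergence for Allen--Cahn and flat flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Since the work of Luckhaus--Sturzenhecker, convergence of approximations of mean curvature flow to a BV solution has been proved under the hypothesis that no area is lost in the limit. We show that this hypothesis can fail, and that the conclusion can fail with it. We construct solutions of the parabolic Allen--Cahn equation in $\bR^3$, with well-prepared initial data of multiplicity one, whose limit grows an annulus of multiplicity two. The limiting phases are not a BV solution. We then find one bounded set of finite perimeter from which the Allen--Cahn equation, the thresholding scheme and the Almgren--Taylor--Wang scheme all converge to these phases along one sequence, and behave differently along another. In particular, flat flows need not be BV solutions. The main step is to desingularise a moving junction by six-ended saddle towers, producing smooth embedded mean curvature flows of large genus on a fixed time interval.
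\end{abstract}
\maketitle

\section{Introduction}
Let $F(u)=\frac12(1-u^2)^2$. As $\eps\to0$, solutions of the parabolic Allen--Cahn equation
\begin{align}\label{AC}
\partial_tu^\eps=\Delta u^\eps-\eps^{-2}F'(u^\eps)
\end{align}
divide $\bR^{n+1}$ into two phases, and the interface between them moves by mean curvature flow,
\[
(\partial_t\mathbf x)^\perp=\mathbf H .
\]
There are two ways to record this interface. One is the reduced boundary of the set $\Omega_t$ on which $u^\eps(\cdot,t)\to1$. The other is the limit $\mu_t$ of the normalised energy measures
\[
\mu^\eps_t=\frac34\left(\frac{\eps|\nabla u^\eps|^2}{2}+\frac{F(u^\eps)}{\eps}\right)dx .
\]
One always has $\mu_t\geq\cH^n\lfloor\partial^*\Omega_t$. The difference is called a \emph{hidden interface}: it carries energy, but does not separate the phases. Initial data are \emph{well prepared} if there is no hidden interface at $t=0$. This article shows that the flow can create one.

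\subsection{Background}
Evans--Soner--Souganidis \cite{ESS} identified the limit of $u^\eps$ away from the level-set flow. Ilmanen \cite{Ilm93} proved that $\mu_t$ is a Brakke flow, and Tonegawa \cite{Ton} proved that its multiplicity is an integer. Bronsard--Stoth \cite{BSt} showed that higher multiplicity can persist if it is built into the initial data. These results leave open whether it can arise from well-prepared data.

The same question is central for the minimising movements scheme of Almgren--Taylor--Wang \cite{ATW} and Luckhaus--Sturzenhecker \cite{LS}. The $L^1$ limits $\Omega_t$ of its discrete flows $\Omega^h_t$, as the time step $h$ tends to zero, are called \emph{flat flows}. Luckhaus--Sturzenhecker proved in 1995 that a flat flow is a distributional, or BV, solution of mean curvature flow, provided that the perimeters converge:
\begin{align}\label{EC}
\int_0^TP(\Omega^h_t)\,dt\longrightarrow\int_0^TP(\Omega_t)\,dt .
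\end{align}
Analogues of \eqref{EC} are assumed by Laux--Otto \cite{LO} for the thresholding scheme and by Laux--Simon \cite{LSi} for the Allen--Cahn equation. For mean convex data the hypothesis was verified by De Philippis--Laux \cite{DPL} (minimising movements) and Fuchs--Laux \cite{FL} (thresholding). Very recently, De Gennaro--Stuvard \cite{DGS} proved that, for $n\le6$, a flat flow is always transported by an integral Brakke flow, which may contain hidden interfaces. They deduce \eqref{EC} when the initial entropy is less than $2$. We know of no earlier example in which \eqref{EC} fails, or in which a flat flow is not a BV solution.

Multiplicity is also an issue in the study of non-uniqueness. Bamler--Kleiner \cite{BK} proved that the outermost flows from a smooth closed surface in $\bR^3$ have multiplicity one. Daniels-Holgate \cite{DH} used the Allen--Cahn equation to construct flows inside a fattening level-set flow, and asked whether the Bamler--Kleiner theory applies to them. For the figure 8, he raised the possibility that the crossing opens into a bar of multiplicity two \cite[\S5.2]{DH}. That picture is the starting point of this article.

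\subsection{Results}
Let $(r,\theta,z)$ be cylindrical coordinates on $\bR^3$, and let $\cC=\{r=1,\ z=0\}$. Our initial surface is obtained by rotating two figure 8 curves with a common double point. We show that a bar of multiplicity two can grow out of this point; see Figure \ref{fig}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.85]
\foreach \p in {1,-1}{\foreach \q in {1,-1}{
\begin{scope}[xscale=\p,yscale=\q]
\draw[thick,fill=black!15] (0,0)..controls(2.1,1.6)and(0.6,2.6)..(0,0);
\end{scope}}}
\begin{scope}[xshift=6cm]
\foreach \p in {1,-1}{\foreach \q in {1,-1}{
\begin{scope}[xscale=\p,yscale=\q]
\draw[thick,fill=black!15] (0.45,0)..controls(2.1,1.25)and(0.9,2.05)..(0.45,0);
\end{scope}}}
\draw[line width=2pt] (-0.45,0)--(0.45,0);
\node at (0,0.3) {$2$};
\end{scope}
\end{tikzpicture}
\caption{A sketch of the profile in the $(r,z)$ half-plane, for $t=0$ and for $t>0$.}\label{fig}
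\end{figure}

\begin{theorem}\label{main}
There exist $T>0$, bounded open sets $\Omega_t\subset\bR^3$ with piecewise smooth boundaries $\Sigma_t$, and annuli $\cA_t=\{z=0,\ a^-(t)\le r\le a^+(t)\}$, for $t\in[0,T]$, with the following properties. We have $\cA_0=\cC$, the width of $\cA_t$ is strictly increasing, and $\cA_t$ meets $\overline{\Omega_t}$ only in its boundary circles. Set
\begin{align}\label{mu}
\mu_t=\cH^2\lfloor\Sigma_t+2\,\cH^2\lfloor\cA_t .
\end{align}
\begin{enumerate}
\item There are smooth, closed, embedded mean curvature flows $M^j_t=\partial E^j_t$, $t\in[0,T]$, such that $\cH^2\lfloor M^j_t\to\mu_t$ and $\chi_{E^j_t}\to\chi_{\Omega_t}$ in $L^1$, uniformly in $t$. The set $E^j_0$ coincides with $\Omega_0$ outside the $1/j$-neighbourhood of $\cC$.
\item There are solutions $u^\eps$ of \eqref{AC} such that $\mu^\eps_t\to\mu_t$ and $u^\eps(\cdot,t)\to2\chi_{\Omega_t}-1$ in $L^1_{\rm loc}$, uniformly in $t\in[0,T]$, as $\eps\to0$. Their initial data are $\tanh(d_\eps/\eps)$, where $d_\eps$ is the signed distance to a smooth closed embedded surface.
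\item The sets $\Omega_t$ are not a BV solution of mean curvature flow on any time interval.
\end{enumerate}
\end{theorem}

Here and below, measures converge in the bounded Lipschitz norm, so total masses converge too. Since $\mu_0=\cH^2\lfloor\partial^*\Omega_0$, the data in (2) are well prepared. By (1), $\mu_t$ is a unit-regular, cyclic, integral Brakke flow \cite{Whi09}. Part (1) also shows that neither BV solutions nor flows of multiplicity one are closed under limits, even when the initial perimeters converge.

The initial data in Theorem \ref{main} depend on $\eps$, whereas a flat flow starts from a fixed set. Our second theorem removes this dependence. It treats three approximations at once: the Allen--Cahn equation with $\eps=h$ and initial value $2\chi_\Omega-1$, as in \cite{DH}; thresholding; and minimising movements. In each case $u^h_\Omega$ denotes the phase function, with values in $[-1,1]$; see Definition \ref{schemes}.

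\begin{theorem}\label{fixed}
Let $\Omega_t$, $\mu_t$ and $T$ be as in Theorem \ref{main}, and let $t_0\in(0,T)$. There exist a bounded open set $\Omega\subset\bR^3$ with $\cH^2(\partial\Omega)=P(\Omega)<\infty$ and a sequence $h_j\to0$ such that:
\begin{enumerate}
\item For each of the three approximations, $u^{h_j}_\Omega(\cdot,t)\to2\chi_{\Omega_t}-1$ in $L^1_{\rm loc}$, uniformly in $t\in[t_0,T]$.
\item For every $t\in[t_0,T]$, any weak limit of the Allen--Cahn energy measures, or of the perimeter measures of the minimising movements, along this sequence is at least $\mu_t$.
\item Along a second sequence $h'_j\to0$, each approximation converges to $-1$ on a non-empty open subset of $\{(x,t):t_0<t<T,\ x\in\Omega_t\}$. Hence none of the three has a limit as $h\to0$.
\end{enumerate}
\end{theorem}

A subsequence of $h_j$ defines a flat flow from $\Omega$ for all $t\ge0$; see \cite{ATW,LS} or \cite[\S2.1]{DGS}. Theorems \ref{main}(3) and \ref{fixed}, with Fatou's lemma, therefore give the following.

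\begin{corollary}
There is a flat flow in $\bR^3$, starting from a bounded set of finite perimeter, which violates \eqref{EC} and is not a BV solution of mean curvature flow.
\end{corollary}

\begin{remark}
The surface $\Sigma_0$ is singular along $\cC$. The boundary of $\Omega$ consists of $\Sigma_0$ and a sequence of small smooth closed surfaces accumulating at $\cC$. We do not decide whether a hidden interface can arise from a \emph{smooth embedded} initial surface, which is the case asked about in \cite[\S5.1]{DH}. Our results show that a proof of multiplicity one in that case must use more than well-preparedness of the data. Nor do we treat the single figure 8, where two branches could balance a double bar only by meeting it tangentially.
\end{remark}

The proof has three steps. First, four sheets can balance the tension of a double sheet while meeting it transversally. This balance is a well-posed boundary condition, and it allows the double sheet to lengthen. Second, we replace each junction circle by $N$ periods of a minimal saddle tower with six ends, two of which are parallel. The tower is unstable, with growth rate of order $N^2$. However, in a suitable symmetry class the number of rapidly growing modes does not depend on $N$, and we cancel them by a small change in the initial surface. Third, we encode infinitely many of the resulting surfaces in one set. Each is encoded by extra components which almost touch $\Sigma_0$. At one chosen value of $h$ they merge with $\Sigma_0$, and at much smaller values they shrink away on their own.

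Desingularisation by Scherk towers is due to Traizet \cite{Tra} and Kapouleas \cite{Kap}. It has been applied to solitons of mean curvature flow, for example in \cite{Ngu,KKM}, and White \cite{Whi09} pointed out that limits of smooth flows can have even junctions. Expanders of arbitrarily large genus from a fixed cone are constructed by Hoffman--Mart\'in--White \cite{HMW}, who also discuss earlier examples of Shao--Zou. All of these solutions are stationary or self-similar, while our gluing problem is time dependent. The strategy of combining a high-order expansion with a spectral estimate is that of de Mottoni--Schatzman \cite{MS}.

\section{Background and Preliminary Results}
We write $\cN_\rho(Z)$ for the open $\rho$-neighbourhood of a set $Z$. Signed distance functions are positive inside. A \emph{smooth set} is a bounded open subset of $\bR^3$ with smooth boundary.

\subsection{Weak Mean Curvature Flow}
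\begin{definition}[BV solution, \cite{LS}]\label{BV}
A family $E_t$ of sets of finite perimeter is a \emph{BV solution} if it has a distributional normal velocity $V\in L^2(\cH^2\lfloor\partial^*E_t\,dt)$ such that
\[
\int\!\!\int_{\partial^*E_t}\dv_{\partial^*E_t}\xi\,d\cH^2dt=-\int\!\!\int_{\partial^*E_t}V\,\nu\cdot\xi\,d\cH^2dt
\]
for all smooth, compactly supported vector fields $\xi(x,t)$.
\end{definition}

For a smooth set $E$, let $v_E$ be the viscosity solution of the level-set equation whose initial value is the signed distance to $\partial E$, truncated at $\pm1$. Then $\{v_E\geq0\}$ and $\{v_E\le0\}$ are the level-set flows of $\overline E$ and $\bR^3\setminus E$. We use the following standard facts \cite{ES,Ilm94}. The level-set flow preserves inclusions, and it agrees with the smooth flow as long as that exists. If two closed sets are disjoint and one is compact, then their flows remain disjoint, and the flow of their union is the union of their flows.

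\subsection{Parabolic Allen--Cahn and the Discrete Schemes}
\begin{definition}\label{schemes}
Let $\Omega$ be bounded and open, and let $h>0$. We write $u^h_\Omega$ for any of the following functions.
\begin{enumerate}
\item \emph{Allen--Cahn}: the bounded solution of \eqref{AC} with $\eps=h$ and initial value $2\chi_\Omega-1$.
\item \emph{Thresholding}: the function equal to $2\chi_{G_k}-1$ for $kh\le t<(k+1)h$, where $G_0=\Omega$, $G_{k+1}=\{\Phi_h*\chi_{G_k}>\frac12\}$, and $\Phi_h$ is the heat kernel at time $h$.
\item \emph{Minimising movements}: as in (2), but with $G_{k+1}$ the open representative of any minimiser of
\[
G\mapsto P(G)+\frac1h\int_{G\triangle G_k}\dist(x,\partial G_k)\,dx .
\]
\end{enumerate}
\end{definition}

Both discrete schemes satisfy a comparison principle: if one initial set is compactly contained in another, then the iterates are nested, for any choice of minimisers. We need two known convergence results. Both concern a fixed smooth initial set.

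\begin{theorem}[Consistency with the level-set flow]\label{consistent}
Let $E$ be a smooth set. For each of the three approximations, $u^h_E\to\sgn v_E$ locally uniformly in $\{v_E\neq0,\ t>0\}$ as $h\to0$.
\end{theorem}

See \cite{ESS,BS} for Allen--Cahn, \cite{Eva,BG} for thresholding, and \cite{Cha,CMP} for minimising movements. Where these results are stated for continuous initial functions, the form above follows by comparison.

\begin{theorem}[{\cite[Theorems 1 and 3]{FLS}}]\label{smoothAC}
Let $\partial E_t$, $t\in[0,T]$, be a smooth, closed, embedded mean curvature flow, and let $d$ be the signed distance to $\partial E_0$. The solution of \eqref{AC} with initial value $\tanh(d/\eps)$ satisfies $u^\eps(\cdot,t)\to2\chi_{E_t}-1$ in $L^1_{\rm loc}$ and $\mu^\eps_t\to\cH^2\lfloor\partial E_t$, uniformly in $t$.
\end{theorem}

In \cite{FLS} the second assertion appears as a bound $C\eps^2$ on a relative energy. This bound gives convergence of the total energies, and convergence of the measures follows by lower semicontinuity.

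\subsection{Flows with a Bar}
Let $e_1,e_2$ be the coordinate vectors of the $(r,z)$ half-plane. If a regular curve $\gamma(x,t)$, $x\in[0,1]$, solves
\begin{align}\label{loop}
\gamma_t=\frac{\gamma_{xx}}{|\gamma_x|^2}-\frac{e_1}{\gamma\cdot e_1},
\end{align}
then its surface of revolution moves by mean curvature. Let $\tau_1$ and $\tau_2$ be the unit tangents at $x=0$ and $x=1$, both pointing into the curve. We impose the boundary conditions
\begin{align}\label{bc}
\gamma(0,t)=\gamma(1,t)=a(t)e_1,\qquad(\tau_1+\tau_2)\cdot e_1=\pm1,
\end{align}
in which $a(t)$ is unknown.

\begin{definition}\label{barflow}
A \emph{flow with a bar} is a pair of smooth solutions $(\gamma^\pm,a^\pm)$ of \eqref{loop}--\eqref{bc} on $[0,1]\times[0,T]$, one for each sign, with values in $\{r>0\}$ and with $a^-\le a^+$, such that for every $t$:
\begin{enumerate}
\item $\gamma^\pm(\cdot,t)$ maps $(0,1)$ injectively into $\{z>0,\ \pm(r-a^\pm)>0\}$;
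\item $\tau^\pm_j=(\pm\cos\alpha^\pm_j,\sin\alpha^\pm_j)$ with $0<\alpha^\pm_1<\alpha^\pm_2<\pi/2$.
\end{enumerate}
Reflect both loops in $\{z=0\}$ and rotate them about the axis. This gives a surface $\Sigma_t$, which bounds a union $\Omega_t$ of four solid rings. Define $\cA_t$ and $\mu_t$ as in Theorem \ref{main}.
\end{definition}

The last condition in \eqref{bc} says that the four sheets of $\Sigma_t$ at a junction circle balance the two copies of $\cA_t$. For a variation $\Gamma$ of $\gamma$, write $\tau_j'[\Gamma]$ for the resulting variation of $\tau_j$.

\begin{lemma}\label{outer}
Let $\gamma$ be one of the loops of a flow with a bar. The linearisation of \eqref{loop} at $\gamma$, with any smooth right-hand side and with boundary conditions
\[
\Gamma(0,t)=b(t)e_1+g_0(t),\qquad\Gamma(1,t)=b(t)e_1+g_1(t),\qquad(\tau_1'[\Gamma]+\tau_2'[\Gamma])\cdot e_1=g_2(t)
\]
for any smooth $g_0,g_1,g_2$, has a smooth solution $(\Gamma,b)$ on $[0,1]\times[0,T]$. We may require $\Gamma(\cdot,0)$ to be supported in any given neighbourhood of $\{0,1\}$.
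\end{lemma}

\begin{proof}
Fold the interval at its midpoint. We obtain a parabolic system for $\Gamma^1(x)=\Gamma(x)$ and $\Gamma^2(x)=\Gamma(1-x)$ on $[0,\frac12]$, with diagonal principal part and the usual transmission conditions at $x=\frac12$. After $b$ is eliminated there are four scalar conditions at $x=0$.

We check the complementing condition there. For $\operatorname{Re}\zeta\geq0$ and $\zeta\neq0$, the decaying solutions of the frozen principal system are $\Gamma^j=c_j\exp(\zeta t-\sqrt\zeta\,|\gamma_x|x)$ with $c_j\in\mathbb C^2$. The homogeneous conditions of order zero give $c_1=c_2=be_1$. The remaining condition reads $b\sqrt\zeta\,(\sin^2\alpha_1+\sin^2\alpha_2)=0$, so $b=0$. By Solonnikov's theory \cite{Sol}, the problem is uniquely solvable in parabolic H\"older spaces for compatible data, and the solution is smooth if the data are compatible to all orders.

Extend the coefficients and the data smoothly to a slightly larger interval $[-t_1,T]$, so that the data vanish near $-t_1$, and solve from zero initial data. This gives a smooth solution $\Gamma$ on $[0,T]$. Now subtract the solution of the homogeneous problem with initial value $\chi\Gamma(\cdot,0)$, where $\chi\in C_c^\infty(0,1)$ equals $1$ outside the given neighbourhood.
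\end{proof}

\begin{remark}\label{nonlinear}
The same linear theory gives short-time existence for \eqref{loop}--\eqref{bc} from compatible initial loops with $0<\alpha_1<\alpha_2<\pi/2$, by the contraction argument used for networks in \cite{BR,MNT}. The solution is smooth up to $t=0$ if the initial loop is compatible to all orders. By the implicit function theorem in $C^{2+\alpha,1+\alpha/2}$, if a solution exists on $[0,T]$, then nearby compatible initial loops have nearby solutions on $[0,T]$.
\end{remark}

\section{Saddle Towers and Energy Estimates}
Fix a flow with a bar. In this section we describe the model for the junction at $a^+$, and we drop the superscript. The model at $a^-$ is obtained by reflecting the first coordinate. Put $\alpha_3=\pi$, so that $\tau_3=-e_1$ is the direction of the bar and $\sum_{j=1}^3\cos\alpha_j=0$. Points of $\bR^2\times\bR/2\pi\bZ$ are written $(X,y)$, with $X=(X_1,X_2)$.

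\subsection{The Six-Ended Tower}
The surfaces we need belong to the family of saddle towers of Karcher \cite{Kar} and P\'erez--Traizet \cite{PT}. We give a formula, since we need smooth dependence on the angles and a positive gap between the parallel ends.

\begin{proposition}\label{tower}
There is a smooth family of complete embedded minimal surfaces $S_t\subset\bR^2\times\bR/2\pi\bZ$, each conformally a sphere with six punctures, with unit normal $\nu$, such that:
\begin{enumerate}
\item The reflections $X_2\mapsto-X_2$ and $y\mapsto-y$ preserve $S_t$ and its normal field.
\item Three of the ends are graphs $\{(s\tau_j+W_j(s,y,t)\nu_j,\ y):s\geq s_0\}$, $j=1,2,3$, where $\nu_j\perp\tau_j$ is the limit of $\nu$, and $W_j=\omega_j(t)+O(e^{-s})$ with all derivatives. The other three ends are their images under $X_2\mapsto-X_2$. Moreover, $\nu_3=e_2$ and $\omega_3>0$.
\item The Jacobi operator $J=\Delta+|A|^2$ has exactly three positive eigenvalues on $L^2(S_t)$, counted with multiplicity. The only Jacobi fields in $H^1$ of the compactified surface are the functions $\nu\cdot e$, $e\in\bR^3$.
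\end{enumerate}
\end{proposition}

\begin{proof}
Let $m_1=1-\sin\alpha_1$ and $m_2=1+\sin\alpha_2$. Since $\sin\alpha_j>1-\cos\alpha_j$ for $j=1,2$, we have $m_2>1+m_1$. So there is a unique $k>1$ with $m_2^2=(m_1+k)(m_1+k^{-1})$. Set $b_1=m_2/(m_1+k)$, $b_2=1$ and $b_3=kb_1$. Then $0<b_1<b_2<b_3$, and
\begin{align}\label{periods}
m_1b_1+b_3=m_2=m_1b_1^{-1}+b_3^{-1}.
\end{align}
For $w$ in the Riemann sphere, $w\neq\pm b_j$, define
\[
X_1=-\sum_j\cos\alpha_j\log|w^2-b_j^2|,\quad
X_2=-\sum_j\sin\alpha_j\log\Big|\frac{w-b_j}{w+b_j}\Big|,\quad
y=\sum_j(-1)^{j+1}\arg\frac{w-b_j}{w+b_j}.
\]
These functions are harmonic, including at $w=\infty$. With $\zeta=w^2$, their $w$-derivatives are $-wP_1$, $-P_2$ and $-iP_3$, where
\[
P_1=\sum_j\frac{\cos\alpha_j}{\zeta-b_j^2},\qquad P_2=\sum_j\frac{b_j\sin\alpha_j}{\zeta-b_j^2},\qquad P_3=\sum_j\frac{(-1)^{j+1}b_j}{\zeta-b_j^2}.
\]
By \eqref{periods}, $P_3-P_2=c\,\zeta/\prod_j(\zeta-b_j^2)$ for some $c\neq0$. Consider $\zeta P_1^2-(P_3-P_2)(P_3+P_2)$. Its double poles cancel, and it is $O(\zeta^{-3})$ at infinity, so it is a constant multiple of $1/\prod_j(\zeta-b_j^2)$. It vanishes at $\zeta=0$, and hence identically. Thus the map is conformal. The form $(P_3-P_2)\,dw$ vanishes only at $0$ and $\infty$, where $P_2\,dw$ does not. So the map is a minimal immersion.

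The reflections in (1) are induced by $w\mapsto-\bar w$ and $w\mapsto\bar w$. They reverse the orientation of both the surface and the ambient space, so they preserve $\nu$. Near $b_j$ we have $X=-\tau_j\log|w-b_j|$ and $y=\pm\arg(w-b_j)$, up to smooth functions of $w$. This gives (2), with
\[
\omega_3=\sum_{j=1}^2\sin\alpha_j\log\frac{b_3+b_j}{b_3-b_j}>0 .
\]

Next we prove embeddedness. On the upper half-plane, the harmonic conjugate of $X$ is the Poisson integral of a step function. Its values are the successive vertices of a convex polygon, whose edges have directions $-\pi,-\alpha_2,-\alpha_1,\alpha_1,\alpha_2,\pi$. By the Rad\'o--Kneser--Choquet theorem \cite[Chapter 3]{Dur}, the conjugate surface is a graph over this polygon. Krust's theorem \cite[\S3.3]{DHS} states that the conjugate of a minimal graph over a convex domain is a graph. Hence $X$ is injective on the upper half-plane. There $0<y<\pi$, since the boundary values of $y$ are $0$ and $\pi$. By symmetry the lower half-plane is embedded in $\{-\pi<y<0\}$. So two sheets can meet only within the mirror planes $y=0,\pi$, which they cross orthogonally. Two distinct minimal discs which meet do so along a curve. Here they would be tangent along that curve, which contradicts unique continuation.

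Finally, the total curvature is $2\pi\chi(S_t)=-8\pi$, so the Gauss map has degree $2$. It has two branch values, and these lie on a great circle. Montiel--Ros \cite[Corollary 15]{MR} proved that, for a holomorphic map $\nu$ of degree $d$ from a compact Riemann surface to $S^2$ with all branch values on a great circle, the operator $\Delta+|\nabla\nu|^2$ has index $2d-1$ and nullity $3$. The associated quadratic form is conformally invariant, and points have zero capacity. This gives (3).
\end{proof}

We parametrise the surfaces $S_t$ by equivariant maps $\Psi_t$ from a fixed surface $S$, smooth in $t$, which use the coordinates $(s,y)$ on the ends. A function on $S$ is \emph{invariant} if it is even under both reflections. We extend $s$ to a smooth invariant function $s\geq1$ on $S$. Among the Jacobi fields in (3), the invariant ones are the multiples of
\[
\nu^1:=\nu\cdot e_1 .
\]
This function has non-zero limits on ends $1$ and $2$, and it tends to zero on end $3$.

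\subsection{The Jacobi Equation}
Call a smooth function on $S\times[0,T]$ \emph{decaying} if it and all its derivatives are $O(e^{-\delta s})$ for every $\delta<1$. Let $\cP$ be the algebra of smooth invariant functions $f$ such that, on the end $j$, $f$ is the sum of a decaying function and a polynomial $\bar f_j(s)$ with coefficients in $C^\infty[0,T]$. The map $f\mapsto\bar f_j$ respects products and derivatives.

\begin{lemma}\label{inner}
For each $f\in\cP$ there is $m\in C^\infty[0,T]$ with the following property. If $\beta_1,\beta_2,\beta_3\in C^\infty[0,T]$ satisfy
\begin{align}\label{flux}
(\beta_1\nu_1+\beta_2\nu_2)\cdot e_1=m,
\end{align}
then there is $p\in\cP$ with $Jp=f$ and $\partial_s\bar p_j(0)=\beta_j$ for $j=1,2,3$.
\end{lemma}

\begin{proof}
First let $f$ be invariant and decaying, with $\int_{S_t}f\nu^1=0$ for all $t$. By symmetry, $f$ is orthogonal to every $\nu\cdot e$. Write $Jp=f$ in a smooth conformal metric on the sphere. The right-hand side is then $O(|w\mp b_j|^{\delta-2})$ at the punctures, so it lies in $L^q$ for some $q>1$. By Proposition \ref{tower}(3) and the Fredholm alternative, there is an invariant solution $p\in W^{2,q}\subset L^\infty$. On each end $(\partial_s^2+\partial_y^2)p=O(e^{-\delta s})$, and a Fourier expansion in $y$ shows that $p$ is a constant plus $O(e^{-\delta s})$.

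Now regard $J$ as acting on invariant functions in H\"older spaces with weight $e^{-\delta s}$, with the domain enlarged by cut-off constants on the ends. We have shown that its kernel is spanned by $\nu^1$ and its range is the annihilator of $\nu^1$. The operator depends smoothly on $t$. Hence so does the solution normalised by $\int p\,\nu^1|A|^2=0$, and this solution lies in $\cP$.

For general $f$, use fixed cut-off functions to define $p^0\in\cP$ with $\partial_s^2\bar p^0_j=\bar f_j$, $\bar p^0_j(0)=0$ and $\partial_s\bar p^0_j(0)=\beta_j$. Then $f-Jp^0$ is decaying. By Green's formula,
\[
\int_{S_t}(f-Jp^0)\,\nu^1=4\pi\Big(m-\sum_{j=1}^3\beta_j\,\nu_j\cdot e_1\Big)
\]
for a smooth function $m$ which does not depend on the $\beta_j$. Since $\nu_3\cdot e_1=0$, the first case applies to $f-Jp^0$ whenever \eqref{flux} holds.
\end{proof}

\subsection{Energy Estimates}
The three positive eigenvalues of $J$ are continuous in $t$, so they lie in a compact subinterval of $(0,\Lambda)$ for some $\Lambda$. The corresponding spectral projection $\Pi_t$ is therefore smooth in $t$. Since $|A|$ decays exponentially, so do the eigenfunctions and their spatial derivatives, at a rate independent of $t$. By the spectral theorem, the form
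\[
Q_t(f)=\int_{S_t}\big(|\nabla f|^2-|A|^2f^2\big)+\Lambda\|\Pi_tf\|^2_{L^2}
\]
is non-negative. It has no spectral gap in $L^2$. The following estimate is our substitute for one.

\begin{lemma}\label{coercive}
There are $C$ and $R_0$ such that, for all $t$, all $R\geq R_0$ and all smooth invariant $f$ supported in $\{s\le R\}$,
\[
\int_{S_t}\big(s|\nabla f|^2+e^{-s/2}f^2\big)\le CR\,Q_t(f)+\frac CR\int_{S_t}f^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathsf H$ be the completion of the invariant functions in $C_c^\infty(S)$ under the norm $\|f\|_*^2=\int(|\nabla f|^2+e^{-s/2}f^2)$. It contains $\nu^1$, and it is contained in $H^1$ of the sphere. Integrating $\partial_sf$ along the ends gives
\begin{align}\label{trace}
\int_{\{s=R\}}f^2\le CR\,\|f\|_*^2\qquad(R\geq s_0).
\end{align}
So $\mathsf H$ embeds compactly in $L^2(e^{-\delta s})$ for every $\delta>0$. Hence $Q_t$ extends to a non-negative form on $\mathsf H$, which is a compact perturbation of $\|\cdot\|_*^2$ and is continuous in $t$.

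Let $f$ lie in the kernel of $Q_t$. Pairing with an invariant eigenfunction $\psi$ of eigenvalue $\mu\in(0,\Lambda)$ gives $(\Lambda-\mu)\int f\psi=0$. So $\Pi_tf=0$, and then $Jf=0$. Conversely, $\nu^1$ lies in the kernel. The kernel is thus $\bR\nu^1$ for every $t$, and $Q_t$ is coercive on its complement, uniformly in $t$. We may therefore write
\[
f=b\,\nu^1+f_1,\qquad b\in\bR,\qquad\|f_1\|_*^2\le CQ_t(f).
\]
The left-hand side in the lemma is at most $Cb^2+CR\|f_1\|_*^2$. Since $\nu^1$ has a non-zero limit on end $1$, \eqref{trace} gives
\[
Rb^2\le C\int_{\{s\le R\}}(f^2+f_1^2)\le C\int f^2+CR^2\|f_1\|_*^2 .\qedhere
\]
\end{proof}

\section{The Family of Smooth Solutions}
This section proves the following desingularisation theorem.

\begin{theorem}\label{glue}
Consider a flow with a bar such that $a^-<a^+$ on $[0,T]$, and let $O\subset\bR^3$ be an open neighbourhood of $\cA_0$. For all large $N$ there is a smooth, closed, embedded mean curvature flow $M^N_t=\partial E^N_t$, $t\in[0,T]$, of genus $4N+1$, with $M^N_0\setminus O=\Sigma_0\setminus O$. As $N\to\infty$,
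\[
\cH^2\lfloor M^N_t\to\mu_t\qquad\text{and}\qquad\chi_{E^N_t}\to\chi_{\Omega_t}\ \text{ in }L^1,
\]
uniformly in $t$.
\end{theorem}

Put $\la=1/N$. Constants may depend on the flow with a bar and on $O$, but not on $\la$. All surfaces and functions will be invariant under $z\mapsto-z$, $\theta\mapsto-\theta$ and $\theta\mapsto\theta+2\pi\la$.

\subsection{The Formal Solution}
We use formal power series in $\la$.

\smallskip
\emph{The outer series.} For each loop we seek
\[
\hat\gamma=\gamma+\sum_{k\geq1}\la^k\gamma_k,\qquad\hat a=a+\sum_{k\geq1}\la^ka_k,
\]
with $\hat\gamma$ solving \eqref{loop}. The bar is replaced by the two graphs $z=\pm\hat z(r,t)$, where $\hat z=\sum_{k\geq1}\la^kz_k$ solves
\begin{align}\label{graph}
\hat z_t=\frac{\hat z_{rr}}{1+\hat z_r^2}+\frac{\hat z_r}{r},\qquad a^-(t)\le r\le a^+(t).
\end{align}
Fix a junction. Three curves leave it in $\{z\geq0\}$: the two ends of the loop, and the upper graph. By Taylor expansion at the junction we write them as
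\[
\ell\mapsto\hat ae_1+\ell\tau_j+Y_j(\ell,\la)\nu_j,\qquad j=1,2,3 .
\]
Here $Y_j$ is a formal series in $(\ell,\la)$ with coefficients in $C^\infty[0,T]$, and $Y_j(0,0)=\partial_\ell Y_j(0,0)=0$.

\smallskip
\emph{The inner series.} Near the junction we use the coordinates $(X,y)$ defined by
\begin{align}\label{coords}
(r,z)=\hat a\,(e_1+\la X),\qquad\theta=\la y .
\end{align}
The Euclidean metric is $(\la\hat a)^2g_\la$, where $g_\la=|dX|^2+(1+\la X_1)^2dy^2$. A family of surfaces $\Psi=(X,y)$ moves by mean curvature if and only if
\begin{align}\label{innereq}
H_{g_\la}=\la\hat a\;g_\la\big(\hat a_t(e_1+\la X)+\la\hat a\,\partial_t\Psi,\ \nu_{g_\la}\big),
\end{align}
where $H$ denotes the normal component of the mean curvature vector. Choose a smooth equivariant vector field $n_t$ along $S_t$, with $n_t\cdot\nu>0$ everywhere and $n_t=\nu_j$ on the end $j$. We seek
\[
\Psi=\Psi_t+\sum_{k\geq1}\la^kp_k\,n_t,\qquad p_k\in\cP .
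\]
On the end $j$ this is the graph of $W=W_j+\sum\la^kp_k$. There \eqref{innereq} is a smooth relation between $t$, $\hat a$, $\hat a_t$ and
\begin{align}\label{args}
\la,\quad\la s,\quad\la W,\quad\la W_t,\quad DW,\quad D^2W,\qquad\text{where }D=(\partial_s,\partial_y).
\end{align}
It follows that the coefficient of $\la^k$ in \eqref{innereq} has the form
\begin{align}\label{orderk}
J\big((n_t\cdot\nu)\,p_k\big)=f_k,
\end{align}
where $f_k\in\cP$ is determined by the $p_i$ and $a_i$ with $i<k$. The function $n_t\cdot\nu-1$ is decaying, so Lemma \ref{inner} applies to \eqref{orderk}. Let $\overline W_j=\omega_j+\sum\la^k\bar p_{k,j}$ be the polynomial part of $W$.

\begin{proposition}\label{formal}
There are formal solutions of \eqref{loop}, \eqref{graph} and \eqref{innereq}, of the above form, such that at both junctions
\begin{align}\label{match}
\overline W_j(s)=\frac{Y_j(\la\hat as,\la)}{\la\hat a},\qquad j=1,2,3 .
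\end{align}
In particular $\bar p_{k,j}$ has degree at most $k+1$. We can arrange that $z_1>0$, and that every $\gamma_k(\cdot,0)$ is supported in a given neighbourhood of $\{0,1\}$.
\end{proposition}

\begin{proof}
We impose the conditions
\begin{gather}
\hat\gamma(j-1,t)=\hat ae_1+\la\hat a\,\overline W_j(0)\,\nu_j\quad(j=1,2),\qquad\hat z(\hat a,t)=\la\hat a\,\overline W_3(0),\label{M1}\\
\partial_\ell Y_j(0,\la)=\partial_s\overline W_j(0)\quad(j=1,2,3).\label{M2}
\end{gather}
They hold at order $\la^0$. Suppose that all terms of order less than $k$ have been found, at both junctions. Then $f_k$ is known, and so is the function $m$ which Lemma \ref{inner} assigns to it.

Let $\beta_j$ be the coefficient of $\la^k$ in $\partial_\ell Y_j(0,\la)$. For $j=1,2$, the vector $\beta_j\nu_j$ is $\tau_j'[\gamma_k]$ plus known terms. So \eqref{flux}, together with \eqref{loop} and the first part of \eqref{M1} at order $\la^k$, is exactly a problem for $(\gamma_k,a_k)$ of the kind solved in Lemma \ref{outer}. We solve it with the required initial support.

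The second part of \eqref{M1} prescribes $z_k$ at $r=a^\pm(t)$ in terms of known quantities, and \eqref{graph} is a linear parabolic equation for $z_k$. We obtain a smooth solution by extending the data to negative times, as in Lemma \ref{outer}. For $k=1$ the equation is homogeneous and the boundary values are $a^\pm\omega_3^\pm>0$. If we extend them by non-negative functions, the strong maximum principle gives $z_1>0$ on $[0,T]$.

All three $\beta_j$ are now known, and they satisfy \eqref{flux}. Lemma \ref{inner} gives $p_k$ satisfying \eqref{orderk}, and \eqref{M2} at order $\la^k$. This completes the induction.

It remains to prove \eqref{match}. Both sides are $y$-independent formal solutions of \eqref{innereq} on the end. For the left-hand side this follows by taking polynomial parts. For the right-hand side it is the outer equation written in the coordinates \eqref{coords}. Both have leading term $\omega_j$. For such a solution, the equation determines $\partial_s^2$ of the $k$-th coefficient from the earlier coefficients. By \eqref{M1} and \eqref{M2}, the two sides have the same value and slope at $s=0$. So they are equal.
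\end{proof}

\subsection{The Approximate Solution}
From now on all series, including $\hat a$, are truncated after the order $K=23$. We define closed surfaces $\tM_t$ as follows. In $\{s\le\la^{-1/2}\}$ at each junction we use the inner series. Beyond $\{s=2\la^{-1/2}\}$ we use the outer series. In between, both are graphs over the ends, and we interpolate with a cut-off function of $\la^{1/2}s$.

Fix $\vartheta_0>0$ so small that the outer curves remain graphs over the ends for $s\le\vartheta_0/\la$, and that these regions at the two junctions are disjoint. Modulo the rotation by $2\pi\la$, each such region of $\tM_t$ is parametrised by $\Psi_t+p\,n_t$ over $\{s\le\vartheta_0/\la\}\subset S$, for some function $p$. Let $g$ and $A_g$ be its metric and second fundamental form in $g_\la$. Let $g_t$ and $A$ be those of $S_t$.

We write $\|\cdot\|_{k,\alpha}$ for the parabolic H\"older norms on the flow $\tM$ after space is dilated by $\la^{-1}$ and time by $\la^{-2}$. The values of functions are not rescaled. Let $V$ be the normal velocity of $\tM_t$.

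\begin{proposition}\label{approx}
For small $\la$ the following hold.
\begin{enumerate}
\item On $\{s\le\vartheta_0/\la\}$ we have $|g-g_t|\le C\la s$ and $|A_g-A|\le C\la$, and the parametrisation moves with bounded velocity in $\bR^3$. Away from the junction circles, $\tM_t$ converges smoothly to $\Sigma_t$ and two copies of $\cA_t$.
\item The surfaces $\tM_t$ are embedded. The dilated flow has uniform bounds on its curvature, its velocity and their derivatives of each order, and a uniform lower bound on its normal injectivity radius.
\item $\|H-V\|_{0,\alpha}\le C\la^{10}$. In particular $|H|+|V|\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have
\begin{align}\label{pbounds}
|p|\le C\la s^2,\qquad|\nabla p|\le C\la s,\qquad|\nabla^ip|\le C_i\la\quad(i\geq2),
\end{align}
and the same bounds hold for time derivatives of $p$. In the inner region this follows from $\deg\bar p_{k,j}\le k+1$. In the outer region it holds because the graph function of the truncated curve is smooth in $(\ell,\la,t)$ and equals $\la a\omega_j+O(\ell^2+\la^2)$. The interpolation preserves these bounds, by \eqref{overlap} below. The metric $g_\la$ differs from the flat one by $O(\la|X|)$, and its Christoffel symbols are $O(\la)$. Since $n_t$ is constant on each end, (1) follows.

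For (2), fix a large $R$. On $\{s\le R\}$ the surface converges smoothly to the embedded surface $S_t$. After decreasing $\vartheta_0$, \eqref{pbounds} shows that for $R\le s\le\vartheta_0/\la$ each end lies in a thin sector about its direction. So ends with different directions are separated. The two parallel ends, and the two sheets over the bar, satisfy $\pm z\geq c\la$, by \eqref{match} and $z_1>0$. Elsewhere the surface converges smoothly to disjoint embedded pieces of $\Sigma_t$. Together with \eqref{pbounds}, this proves (2).

For (3), the outer series has error $O(\la^{K+1})$. In the region $s\le2\la^{-1/2}$, put $\varrho=\la s\le2\la^{1/2}$. By the degree bound, each quantity in \eqref{args} is a polynomial in $\varrho$ whose coefficients are bounded independently of $s$. The error in \eqref{innereq} vanishes through order $K$ at $\varrho=0$, so it is $O(\varrho^{K+1})$ by Taylor's theorem. In the same way, \eqref{match} shows that for $\la^{-1/2}\le s\le2\la^{-1/2}$ the inner and outer graph functions differ by
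\begin{align}\label{overlap}
O(\la^{-1}\varrho^{K+1})+O(e^{-s/2})=O(\la^{11}).
\end{align}
The same reasoning applies to all derivatives in $s$, $y$ and $t$. So \eqref{innereq} holds up to $O(\la^{11})$ after interpolation. Dividing by $\la\hat a$ gives (3).
\end{proof}

\subsection{The Linearised Flow}
Let $L=\Delta+|A_{\tM}|^2$ be the Jacobi operator of $\tM_t\subset\bR^3$, and let $D_t$ be the time derivative along normal trajectories. In this subsection $\ip\cdot\cdot$ and $\|\cdot\|$ refer to $L^2(\tM_t)$. The next lemma says that, on invariant functions, the instability of $L$ is bounded independently of $\la$ outside a fixed number of directions.

\begin{lemma}[Spectral Lemma]\label{spectral}
For small $\la$ there are smooth invariant functions $\psi_1,\dots,\psi_d$ on $\tM$, with $d\le6$, which are orthonormal at each time and supported in the regions $\{s\le\la^{-1/2}\}$, such that $\|D_t\psi_i\|+\|\psi_i\|_{2,\alpha}\le C\la^{-1}$ and, for invariant $\phi$,
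\begin{align}
\ip{L\phi}{\phi}&\geq c\la^{-2}\|\phi\|^2&&\text{if }\phi\in\operatorname{span}\{\psi_i\},\label{unstable}\\
\ip{L\phi}{\phi}&\le C\|\phi\|^2&&\text{if }\phi\perp\psi_1,\dots,\psi_d.\label{stable}
\end{align}
\end{lemma}

\begin{proof}
At each junction, take an orthonormal basis of the invariant part of the range of $\Pi_t$, smooth in $t$. Cut these functions off between $s=\frac12\la^{-1/2}$ and $s=\la^{-1/2}$, transfer them to $\tM_t$, and orthonormalise. By exponential decay and Proposition \ref{approx}(1), cutting off and replacing $(g_t,A)$ by $(g,A_g)$ changes their inner products and their Jacobi form by $O(\la)$. Scaling gives \eqref{unstable} and the H\"older bound. The operator $D_t$ differs from the time derivative in our parametrisation by a bounded tangential vector field, and $\|\nabla\psi_i\|\le C\la^{-1}$. This bounds $\|D_t\psi_i\|$.

For \eqref{stable}, let $\vartheta\in(0,\vartheta_0)$ be a small constant, chosen below. Take invariant cut-off functions with $\zeta_0^2+\zeta_+^2+\zeta_-^2=1$ and $|\nabla\zeta_i|\le C/\vartheta$ on $\tM_t$, where $\zeta_\pm$ equals $1$ on $\{s\le\vartheta/(2\la)\}$ and is supported in $\{s\le\vartheta/\la\}$ at the junction $a^\pm$. Then
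\[
\ip{L\phi}{\phi}=\sum_i\ip{L(\zeta_i\phi)}{\zeta_i\phi}+\sum_i\int|\nabla\zeta_i|^2\phi^2 .
\]
The curvature is bounded on the support of $\zeta_0$, so only the functions $f=\zeta_\pm\phi$ need attention.

Regard $f$ as a function on $S$. It is $g$-orthogonal to the cut-off eigenfunctions, and hence $\|\Pi_tf\|_{L^2(S_t)}\le C\la\|f\|_{L^2(S_t)}$. Using Proposition \ref{approx}(1) and $|A|\le Ce^{-s}$, and then Lemma \ref{coercive} with $R=\vartheta/\la$, we find
\begin{align*}
\int\big(|A_g|^2f^2-|\nabla f|_g^2\big)\,d\mu_g
&\le-Q_t(f)+C\la\int_{S_t}\big(s|\nabla f|^2+e^{-s/2}f^2\big)+C\la^2\int_{S_t}f^2\\
&\le-(1-C\vartheta)\,Q_t(f)+C\vartheta^{-1}\la^2\int_{S_t}f^2 .
\end{align*}
Here $C$ does not depend on $\vartheta$. Fix $\vartheta$ with $C\vartheta\le1$. Since $Q_t\geq0$, scaling back to $\tM_t$ gives $\ip{Lf}{f}\le C\|f\|^2$.
\end{proof}

Solutions of the linearised initial value problem can grow like $e^{ct/\la^2}$. We avoid this growth by prescribing the unstable components at the final time.

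\begin{proposition}\label{linear}
For small $\la$ there is a linear map which assigns to each invariant H\"older continuous function $f$ on $\tM$ an invariant solution of $D_t\phi-L\phi=f$ with
\[
\phi(\cdot,0)\in\operatorname{span}\{\psi_i(\cdot,0)\},\qquad\|\phi\|_{2,\alpha}\le C\la^{-2}\|f\|_{0,\alpha}.
\]
\end{proposition}

\begin{proof}
Let $\phi$ be any invariant solution. Write $\phi=\phi^\parallel+\phi^\perp$, where $\phi^\parallel=\sum\ip\phi{\psi_i}\psi_i$, and set
\[
\cE=\|\phi^\perp\|^2-\|\phi^\parallel\|^2=\|\phi\|^2-2\sum_i\ip\phi{\psi_i}^2 .
\]
The area element changes at the bounded rate $-HV$. Since $L$ is symmetric,
\[
\ip{L\phi}{\phi}-2\ip{L\phi}{\phi^\parallel}=\ip{L\phi^\perp}{\phi^\perp}-\ip{L\phi^\parallel}{\phi^\parallel}.
\]
Lemma \ref{spectral} therefore gives
\[
\tfrac12\cE'\le C\|\phi\|^2-c\la^{-2}\|\phi^\parallel\|^2+C\la^{-1}\|\phi^\parallel\|\,\|\phi\|+\|f\|\,\|\phi\| .
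\]
Apply Young's inequality, and use $\|\phi\|^2=\cE+2\|\phi^\parallel\|^2$. For small $\la$ we obtain
\[
\cE'\le C\cE-\|\phi\|^2+\|f\|^2 .
\]
Suppose now that $\phi^\perp(0)=0$ and $\phi^\parallel(T)=0$. Then $\cE(0)=-\|\phi(0)\|^2$ and $\cE(T)\geq0$. Multiplying by $e^{-Ct}$ and integrating gives
\begin{align}\label{L2}
\|\phi(0)\|^2+\int_0^T\|\phi\|^2\,dt\le C\int_0^T\|f\|^2\,dt .
\end{align}

For each initial value in $\operatorname{span}\{\psi_i(\cdot,0)\}$, solve the equation forwards. The map $\phi(0)\mapsto\phi^\parallel(T)$ is an affine map between spaces of dimension $d$. Its linear part is injective, by \eqref{L2} with $f=0$. So exactly one initial value gives $\phi^\parallel(T)=0$, and the resulting solution depends linearly on $f$.

Finally, apply the local Schauder estimates on unit parabolic cylinders of the dilated flow. Their constants are uniform by Proposition \ref{approx}(2). Dilation multiplies the space-time $L^2$ norm by $\la^{-2}$, and the dilated $C^{2,\alpha}$ norm of $\phi(0)$ is at most $C\la^{-1}\|\phi(0)\|$. Since $\tM_t$ has bounded area, \eqref{L2} gives the claim.
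\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
The normal graph of $\phi$ over $\tM_t$ moves by mean curvature if and only if
\[
D_t\phi-L\phi=(H-V)+\cR(\phi),
\]
where $\cR$ is a smooth function of $(\phi,\nabla\phi,\nabla^2\phi)$ vanishing to second order at $0$. After dilation the graph has height $\phi/\la$, and velocities are multiplied by $\la$. So Proposition \ref{approx}(2) gives
\[
\|\cR(\phi)-\cR(\phi')\|_{0,\alpha}\le C\la^{-3}\big(\|\phi\|_{2,\alpha}+\|\phi'\|_{2,\alpha}\big)\|\phi-\phi'\|_{2,\alpha}
\]
whenever both norms are at most $c\la$. Compose the right-hand side of the equation with the solution map of Proposition \ref{linear}. On the ball $\|\phi\|_{2,\alpha}\le\la^7$, the resulting map has size at most $C\la^{-2}(\la^{10}+\la^{11})$ and Lipschitz constant at most $C\la^2$. For small $\la$ it has a fixed point $\phi$.

Let $M^N_t$ be the graph of $\phi$. It is embedded, by Proposition \ref{approx}(2). It is smooth, since its initial surface is smooth. It consists of $2N$ truncated copies of $S$, joined by annuli, so its Euler characteristic is $-8N$. The function $\phi(\cdot,0)$ is supported within $C\la^{1/2}$ of the junction circles. If the $\gamma_k(\cdot,0)$ are supported close enough to $\{0,1\}$, it follows that $M_0^N\setminus O=\Sigma_0\setminus O$. The regions $\{s\le\vartheta/\la\}$ have area at most $C\vartheta$ for small $\la$. The convergence statements now follow from Proposition \ref{approx}(1).
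\end{proof}

\section{Examples}
\subsection{The Double Figure 8}
We first construct a flow whose bar grows from length zero.

\begin{lemma}\label{birth}
There is a flow with a bar on some interval $[0,T]$ with $a^\pm(0)=1$ and $\pm a^\pm_t>0$. For every $\rho>0$ there is a second flow with a bar on $[0,T]$, with $a^-<a^+$ throughout, whose loops are within $\rho$ of those of the first in $C^2$ at every time. The initial loops of the two flows coincide outside the disc of radius $\rho$ about $e_1$.
\end{lemma}

\begin{proof}
Take $\cos\alpha_1=\frac23$ and $\cos\alpha_2=\frac13$ for both signs. Prescribe the Cauchy data
\[
\gamma^\pm(0,t)=\gamma^\pm(1,t)=(1\pm t)e_1,\qquad\gamma^\pm_x(0,t)=\tau_1^\pm,\qquad\gamma^\pm_x(1,t)=-\tau_2^\pm .
\]
These satisfy \eqref{bc}. Solving \eqref{loop} for $\gamma_{xx}$ determines a formal power series solution at each endpoint. By Borel's lemma there are initial loops which have the corresponding jets at $t=0$ and satisfy conditions (1) and (2) of Definition \ref{barflow}. They are compatible to all orders. Remark \ref{nonlinear} gives smooth solutions, and $a^\pm_t(0)=\pm1$. The conditions in Definition \ref{barflow} persist for a short time, which proves the first assertion.

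If $\gamma$ solves \eqref{loop}--\eqref{bc}, then so does $\kappa\gamma(x,t/\kappa^2)$ for any $\kappa>0$. Let $\chi$ be a cut-off function which equals $1$ near $\{0,1\}$ and is supported where $|\gamma^\pm(x,0)-e_1|<\rho/2$. The loops $(1\pm\delta\chi)\gamma^\pm(\cdot,0)$ agree near their endpoints with the initial values of dilated solutions. So they are compatible to all orders. By Remark \ref{nonlinear}, for small $\delta>0$ their solutions exist on $[0,T]$ and are close to $\gamma^\pm$. They satisfy $a^\pm(0)=1\pm\delta$ and $\pm a_t^\pm>0$.
\end{proof}

From now on $\Omega_t$, $\Sigma_t$, $\cA_t$ and $\mu_t$ refer to the first flow in Lemma \ref{birth}.

\begin{proof}[Proof of Theorem \ref{main}]
For (1), apply Theorem \ref{glue} to the second flow of Lemma \ref{birth}, with $\rho=1/(2j)$ and $O=\cN_{1/j}(\cC)$, and take $N=N(j)$ sufficiently large.

For (2), apply Theorem \ref{smoothAC} to each flow $M^j_t$. Let $d_\eps$ be the signed distance to $M_0^{j(\eps)}$, where $j(\eps)\to\infty$ sufficiently slowly as $\eps\to0$.

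For (3), let $\cC_t^\pm$ be the junction circles and let $e_r$ be the radial unit vector. By \eqref{bc}, the outward conormals of the four sheets of $\Sigma_t$ along $\cC_t^\pm$ sum to $\mp2e_r$. Hence
\[
\int_{\Sigma_t}\dv_{\Sigma_t}\xi=-\int_{\Sigma_t}\mathbf H\cdot\xi-2\int_{\cC_t^+}\xi\cdot e_r+2\int_{\cC_t^-}\xi\cdot e_r .
\]
For $t>0$ the two circles are distinct. So on any time interval the first variation has a non-zero part which is singular with respect to $\cH^2\lfloor\Sigma_t\,dt$. This is incompatible with Definition \ref{BV}.
\end{proof}

\subsection{A Single Initial Set}
The next lemma says that, at a fixed value of $h$, the approximations do not see sufficiently thin gaps in the initial set.

\begin{lemma}\label{robust}
Let $E\subset B_R$ be a smooth set, let $Z\supset\partial E$ be a compact set of measure zero, let $K\subset\{v_E\neq0,\ t>0\}$ be compact, and let $\kappa>0$. For every sufficiently small $h$ there is $\eta>0$ with the following property. If $\Omega\subset B_R$ is open and
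\[
|\Omega\triangle E|<\eta,\qquad\partial\Omega\subset\cN_\eta(Z),
\]
then each of the three approximations satisfies $|u^h_\Omega-\sgn v_E|\le\kappa$ on $K$.
\end{lemma}

\begin{proof}
For the Allen--Cahn equation, the maximum principle gives
\[
|u^h_\Omega-u^h_E|\le2e^{Ct/h^2}\,\Phi_t*\chi_{\Omega\triangle E}\le Ce^{Ct/h^2}t^{-3/2}\eta .
\]
So the claim follows from Theorem \ref{consistent}.

For the discrete schemes, let $d$ be the signed distance to $\partial E$, and put $E^\delta=\{d>-\delta\}$. Fix $\delta>0$ so small that $E^{\pm2\delta}$ are smooth and $|v_E|>3\delta$ on $K$. It suffices to show that the first iterate from $\Omega$ satisfies
\begin{align}\label{first}
E^{-\delta}\subset G_1\subset E^\delta .
\end{align}
Indeed, we may then compare with the schemes started from $E^{\pm2\delta}$ and apply Theorem \ref{consistent}, since $v_{E^{\pm2\delta}}$ has the sign of $v_E\pm2\delta$. For thresholding, \eqref{first} follows from $|\Phi_h*(\chi_\Omega-\chi_E)|\le Ch^{-3/2}\eta$.

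For minimising movements, fix $h$. Consider sets $\Omega^i$ satisfying the hypotheses with $\eta_i\to0$, and first iterates $G^i\subset B_R$. After passing to a subsequence, the signed distance functions of $\Omega^i$ converge locally uniformly to some $d_\infty$. This function is non-negative on $E$ and non-positive outside $E$, and $|d_\infty|\geq\dist(\cdot,Z)$. The $G^i$ are almost minimisers of perimeter, with constants independent of $i$. By \cite[\S21.5]{Mag}, a subsequence converges in $L^1$ to a minimiser $G$ of
\[
P(G)+\frac1h\int_{G\triangle E}|d_\infty|,
\]
and every limit of points of $\partial G^i$ lies in $\partial G$.

Comparison with $E$ gives $\int_{G\triangle E}\dist(\cdot,Z)\le hP(E)$. Hence
\begin{align}\label{vol}
|G\triangle E|\le|\cN_{\sqrt h}(Z)|+\sqrt h\,P(E),
\end{align}
and the right-hand side tends to zero with $h$. Suppose that $x\in\partial G$ and $d(x)\le-\delta/2$. For $\rho<\delta/2$, removing $B_\rho(x)$ from $G$ does not increase the integral term, so $P(G)\le P(G\setminus B_\rho(x))$. The isoperimetric inequality then gives the usual density estimate $|G\cap B_{\delta/2}(x)|\geq c\delta^3$, with $c$ universal. For small $h$ this contradicts \eqref{vol}. The same argument, applied to the complement, excludes $d(x)\geq\delta/2$.

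So $\partial G^i\subset\{|d|<\delta\}$ for large $i$. Each of the finitely many components of $\{|d|\geq\delta\}$ then lies either in $G^i$ or in its complement, and \eqref{vol} decides which. Thus $G^i$ satisfies \eqref{first} for large $i$. The required smallness of $h$ depends only on $E$, $Z$ and $\delta$, so this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
In this proof, symmetric differences which serve as initial sets are replaced by their interiors. Fix a ball $B_R$ containing $\overline{\Omega_0}$ and $\cN_1(\cC)$.

\smallskip
\emph{Step 1: two barriers.} For $\rho\le\frac13$, the boundary of $\cN_\rho(\cC)$ has mean curvature at least $1/(2\rho)$. So the level-set flow of any compact subset of $\cN_\rho(\cC)$ vanishes by time $\rho^2$. Fix $\rho_0<\min\{\frac13,\sqrt{t_0}\}$.

Next, choose a smooth, compactly supported function $f_0\geq0$ on $\{z=0\}$, not identically zero, such that $\overline{\Omega_0}\setminus\cC\subset\{|z|>f_0\}$. Its graphical mean curvature flow $f$ is strictly positive for $t>0$. Since $\overline{\Omega_t}$ meets $\{z=0\}$, there is a compact set with non-empty interior
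\[
K_*\subset\{(x,t):t_0<t<T,\ x\in\Omega_t,\ |z|<f\}.
\]
If $E\subset\Omega_0$ is a smooth set whose closure misses $\cC$, then avoidance gives $v_E<0$ on $K_*$.

\smallskip
\emph{Step 2: the induction.} We construct numbers $\rho_j,h_j,\eta_j>0$ and smooth sets $U_j\Subset\cN_{\rho_j}(\cC)\setminus\Sigma_0$, with pairwise disjoint closures. Suppose this has been done for $i<j$. Choose $\rho_j<\rho_{j-1}/2$ so small that the closed tube $\mathcal T_j=\overline{\cN_{\rho_j}(\cC)}$ satisfies $\cH^2(\Sigma_0\cap\mathcal T_j)<2^{-j}$ and
\begin{align}\label{small}
\mathcal T_j\cap\overline{U_i}=\emptyset,\qquad\rho_j<\eta_i,\qquad|\mathcal T_j|<\eta_i/2\qquad\text{for all }i<j .
\end{align}
We now choose a smooth set $E_j$ which coincides with $\Omega_0$ outside $\cN_{\rho_j/2}(\cC)$ and has $\cH^2(\partial E_j\cap\mathcal T_j)<2^{-j}$. We also choose a compact set $K_j\subset\{v_{E_j}\neq0,\ t\geq t_0\}$ and a number $\kappa_j>0$.

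If $j$ is even, we obtain $E_j\subset\Omega_0$ by rounding off the corners of the four rings. We take $K_j=K_*$ and $\kappa_j=1/j$.

If $j$ is odd, we let $E_j$ be the initial set of a flow $\partial E_{j,t}$ from Theorem \ref{main}(1), with a sufficiently large index greater than $j$. Let $\xi_j(x,t)$ be a smooth, compactly supported extension of its outward normal, with $|\xi_j|\le1$. Let $B^j\supset B_j$ be a closed ball containing the support of every $\xi_j(\cdot,t)$. We take
\[
K_j=\{(x,t)\in B^j\times[t_0,T]:\dist(x,\partial E_{j,t})\geq\kappa_j\}.
\]
Here $\kappa_j$ is chosen so small that any function $u$ with $|u|\le1$, and with $|u-\sgn v_{E_j}|\le\kappa_j$ on $K_j$, satisfies
\begin{align}\label{close}
\big(1+\|\xi_j\|_{C^1}\big)\,\big\|u(\cdot,t)-(2\chi_{E_{j,t}}-1)\big\|_{L^1(B^j)}\le1/j\qquad\text{for }t\in[t_0,T].
\end{align}

In both cases, set
\[
E_j'=E_j\triangle\bigcup_{i<j}U_i,\qquad Z_j=\Sigma_0\cup\partial E_j'.
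\]
For $i<j$ the set $\overline{U_i}$ misses $\Sigma_0\cup\mathcal T_j$, and hence misses $\partial E_j$. So $E'_j$ is smooth. Its closure lies in the disjoint union of $\overline{E_j}$ and a compact subset of $\cN_{\rho_0}(\cC)$. The same statement holds for the complements of $E_j'$ and $E_j$. By Step 1, for $t\geq t_0$ we have $\{v_{E_j'}\geq0\}\subset\{v_{E_j}\geq0\}$ and $\{v_{E_j'}\le0\}\subset\{v_{E_j}\le0\}$. Thus $v_{E'_j}$ and $v_{E_j}$ have the same non-zero sign on $K_j$. Apply Lemma \ref{robust} to $(E_j',Z_j,K_j,\kappa_j)$. This gives $h_j<1/j$ and $\eta_j>0$.

It remains to choose $U_j$. Let $D_j=(\Omega_0\triangle E_j)\setminus(\Sigma_0\cup\partial E_j)$. This is an open subset of $\cN_{\rho_j/2}(\cC)$. Its boundary lies in the compact set $(\Sigma_0\cup\partial E_j)\cap\mathcal T_j$, which has area less than $2^{1-j}$ and is contained in finitely many smooth surfaces. The Minkowski content of such a set equals its area \cite[3.2.39]{Fed}. So, for small $\delta$,
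\[
|\{0<\dist(\cdot,\bR^3\setminus D_j)<3\delta\}|\le C2^{-j}\delta .
\]
Mollify this distance function at a scale much smaller than $\delta$. By the coarea formula and Sard's theorem, the result has a regular value in $(\delta,2\delta)$ whose level set has area at most $C2^{-j}$. Let $U_j$ be the corresponding superlevel set. If $\delta$ is small enough, then
\begin{align}\label{seed}
U_j\Subset D_j,\qquad P(U_j)\le C2^{-j},\qquad|D_j\setminus U_j|<\eta_j/2,\qquad\partial U_j\subset\cN_{\eta_j}(Z_j).
\end{align}

\smallskip
\emph{Step 3: conclusion.} Set
\[
\Omega=\Omega_0\triangle\bigcup_{j\geq1}U_j .
\]
The sets $U_j$ accumulate only at $\cC$. So $\partial\Omega$ is the disjoint union of $\Sigma_0$ and the surfaces $\partial U_j$, and $\cH^2(\partial\Omega)=P(\Omega)<\infty$. Up to a null set, $\Omega\triangle E_j'$ is contained in $(D_j\setminus U_j)\cup\mathcal T_{j+1}$. By \eqref{small} and \eqref{seed},
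\[
|\Omega\triangle E_j'|<\eta_j\qquad\text{and}\qquad\partial\Omega\subset\cN_{\eta_j}(Z_j)
\]
for every $j$. Lemma \ref{robust} now gives $|u^{h_j}_\Omega-\sgn v_{E_j}|\le\kappa_j$ on $K_j$, for all three approximations.

Along the even indices, $u^{h_j}_\Omega\to-1$ on $K_*$. Along the odd indices, \eqref{close} and Theorem \ref{main}(1) give $u^{h_j}_\Omega(\cdot,t)\to2\chi_{\Omega_t}-1$. This proves (1) and (3).

For (2), let $j$ be odd and put $w_j=\frac34\int_{-1}^{u}(1-\sigma^2)\,d\sigma$, where $u=u^{h_j}_\Omega(\cdot,t)$. For minimising movements, $|Dw_j|$ is the perimeter measure. For Allen--Cahn, $|Dw_j|\le\mu_t^{h_j}$ by Young's inequality. For $0\le\varphi\in C^1_c(\bR^3)$, \eqref{close} gives
\[
\int\varphi\,d|Dw_j|\geq\int w_j\dv(\varphi\,\xi_j)\,dx\geq\int_{\partial E_{j,t}}\varphi\,d\cH^2-\frac Cj\|\varphi\|_{C^1}.
\]
The right-hand side converges to $\int\varphi\,d\mu_t$, which proves (2).
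\end{proof}

\end{document}
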